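**Harmonic Analysis**

Claude

*Autonomous unpublished manuscript*

# Additive energy and compressive sampling on cyclic groups
### Énergie additive et échantillonnage parcimonieux sur les groupes cycliques

**Résumé.** Combien de fréquences aléatoires faut-il pour que l'extrapolation minimale restitue à la fois tous les signaux à $T$ termes sur $\mathbb Z_N$ ? Nous montrons que $O(T(\log N+(\log\log N)^C\log T))$ suffisent. Cet ordre est optimal lorsque $\log T\le\log N/(\log\log N)^C$.

**Abstract.** We want to recover, by $\ell^1$ minimization from one random set of frequencies, every signal on $\mathbb Z_N$ with at most $T$ nonzero values. The best known sufficient number of frequencies has order $T\log T\log(N/T)$, which is sharp for the Walsh system. 1) Can one do better on a cyclic group? 2) Can one reach the order $T\log N$ known for a single signal? We answer 1) by proving that $O(T(\log N+(\log\log N)^C\log T))$ frequencies suffice, for all $N$ and $T$. This answers 2) when $\log T\le\log N/(\log\log N)^C$, and up to a power of $\log\log N$ otherwise. The main tool is a short description of the sets on which a Fourier transform is large.

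---

Our starting point is statement T2 of Kahane [1], which recovers all $T$-term signals from about $T^2\log N$ random frequencies. We first recall the problem and what is now known.

Identify $G=\mathbb Z_N$ with its dual, and write
$$e(\xi)=e^{2\pi i\xi},\qquad f_x(\omega)=\sum_{t\in G}x(t)e(-\omega t/N),\qquad \hat x=N^{-1/2}f_x .$$
Each frequency belongs to $\Omega$ independently with probability $\tau$, and $m=\tau N$. The desired property is:

*(i) Every $x$ with at most $T$ nonzero values is the only minimizer of $\|y\|_1$ subject to $\hat y|_\Omega=\hat x|_\Omega$.*

For one prescribed $x$, Candès, Romberg and Tao [2] need only $m\ge CT\log N$. For (i), Candès and Tao [3] obtained $T\log^6N$. The logarithms were reduced by Rudelson and Vershynin [4], by Bourgain [5], and by Haviv and Regev [6], who reached $T\log^2T\log N$. The best bound we know is due to Burstein, Iosevich and Krause [7]. For $0<\eta\le1/2$, consider the condition:

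*(ii) Whenever $\|z\|_1^2\le T\|z\|_2^2$, we have $\sum_{\omega\in\Omega}|\hat z(\omega)|^2\ge(1-\eta)\tau\|z\|_2^2$.*

**Theorem BIK.** *Condition (ii) and the corresponding upper bound hold with high probability when*
$$C_\eta\,T\log(2T)\log(2eN/T)\le m\le N/2.\tag{1}$$

Condition (ii) for $4T$ implies (i). Indeed, if $x$ is supported on $S$ with $|S|\le T$, and $\|x+z\|_1\le\|x\|_1$, then $\|z\|_1\le2\|z1_S\|_1\le2\sqrt T\|z\|_2$.

Theorem BIK also holds for the Walsh system. There (1) is the right order as soon as $T$ and $N/T$ exceed a fixed power of $\log N$ [8]. Is it the right order on $\mathbb Z_N$? It is not. We shall prove (ii), with high probability, under the assumption
$$m\ge C_\eta\,T\big(\log N+(\log\log N)^{C}\log T\big),\tag{2}$$
where $C$ is absolute. This is T3 below; T1 and T2 are the structural statements leading to it.

The last part of the proof uses the entropic descent of [7] and its comparison of two samples. What is new is the structure that makes this descent cheaper. Green [9] used Freiman's theory to separate $\mathbb Z_N$ from $\mathbb Z_2^n$ in a problem on random Cayley graphs. T1 is akin to the counting theorem of Conlon, Fox, Pham and Yepremyan [10], who also grow a set from few differences. Approximation by samples follows Maurey, and Croot and Sisask [11].

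Write $E(A)$ for the number of solutions of $a+b=c+d$ in $A$. The letters $C,c$ denote positive absolute constants that may change at each occurrence. Besides elementary probability inequalities, we use four results.

* Reiher–Schoen [12, Theorem 1.2]. If $E(A)\ge|A|^3/K$, some $A'\subset A$ has $|A'|\ge|A|/(2\sqrt K)$ and $|A'-A'|\le CK^4|A'|$.
* Sanders [13, Theorem 1.1]. If $|A-A|\le K|A|$, then $2A-2A$ contains a sum of a subgroup and $O(\log^63K)$ arithmetic progressions, of size at least $e^{-C\log^73K}|A|$.
* Plünnecke and Ruzsa [14]. If $|A-A|\le K|A|$, then $|rA-sA|\le K^{r+s}|A|$. Any $A$ is covered by at most $|A+W|/|W|$ translates of $W-W$.
* Talagrand's inequality [15]. Let $Y_l$ be independent centred vectors in a Hilbert space, with $\|Y_l\|\le b$ and $\sum\mathbf E|\langle Y_l,\psi\rangle|^2\le\sigma^2$ for all unit $\psi$. Then $\|\sum Y_l\|\le2\mathbf E\|\sum Y_l\|+C(\sigma\sqrt s+bs)$ with probability at least $1-e^{-s}$.

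Put $L=\log N$ and $\lambda=\log L$. Since $m\le N$, (2) lets us assume that $N$ is large. The sign $\int$ denotes the mean over frequencies. Put
$$p_A=1_A/|A|,\qquad I_d(A)=|A|\int|f_{p_A}|^{2d}\le1 .$$
The quantity $|A|^{2d-1}I_d(A)$ counts solutions of a linear equation, so it increases with $A$.

We shall take a union bound over sets with short descriptions. A *description* is a finite sequence of positive integers, decoded by a rule that depends only on $N$ and knows when to stop. The rule performs the finitely many kinds of constructions used below, and may reuse objects already constructed. The integer $i$ costs $\log(2i^2)$, and $\ell(\Gamma)$ is the least total cost of a description of $\Gamma\subset G$. Thus
$$\sum_\Gamma e^{-\ell(\Gamma)}\le1.\tag{3}$$
A point, an operation or a numerical parameter costs $O(L)$. Thresholds are always rounded to rationals of height $N^{O(1)}$.

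Random samples can be described more cheaply. Let $S\subset S'$, with $S'$ already described, and let each point of $S$ carry a label in $\{\pm1,\pm i\}$. Suppose that $k$ independent uniform points of $S$, with their labels, have a certain property with probability at least $1/2$. Then some sample with that property costs
$$O\big(k\log(4|S'|/|S|)+L\big).\tag{4}$$
This is the usual removal of shared randomness. A uniform element of $(S'\times\{\pm1,\pm i\})^k$ is such a sample with probability at least $q=\frac12(|S|/4|S'|)^k$. Our properties depend on boundedly many sets, labellings and parameters, so there are at most $e^{CN}$ of them. Hence, for each $(S',k)$, some fixed sequence of draws meets every one of them within its first $CN/q$ terms. We build that sequence into the rule and give the index.

Two lemmas prepare the first structural statement.

**Lemma 1.** *Let $d\ge2$, $2\le M\le N$ and $I=I_d(A)\ge M^{-d}$. There is $\Gamma\subset dA-(d-1)A$ with*
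$$\ell(\Gamma)\le Cd^2M^4L^2,\qquad|A\cap\Gamma|\ge c|A|/M^2,\qquad|\Gamma|\le CL|A\cap\Gamma|/I .$$

*Proof.* Let $n=|A|$ and $\phi=f_{p_A}$. Let $v$ be the probability on $dA-(d-1)A$ with $f_v=\phi|\phi|^{2d-2}$, so that $v(A)=I$. Hölder's inequality for the probability density $n|\phi|^2$ gives $n\int|\phi|^{2d-j}\le M^jI$ for $j=1,2$. In particular $v\le MI/n$.

Put $\alpha=1/(200dM^2)$. By Hoeffding's inequality, some sample of $C\alpha^{-2}L$ points of $A$ approximates $\phi$ uniformly within $\alpha$. Replace this approximation by $0$ where its modulus is below $2\alpha$. The result $\psi$ satisfies $|\psi-\phi|\le\min(3\alpha,|\phi|)$. Define $v'$ by $f_{v'}=\psi|\psi|^{2d-2}$. Separating the frequencies where $|\phi|\ge6d\alpha$ from the others,
$$\|v'-v\|_\infty\le6d\alpha\int\max(|\phi|,|\psi|)^{2d-2}\le\frac{6d\alpha}n\big(3M^2I+4M^{8-4d}\big)\le\frac I{4n}.$$
By dyadic pigeonholing, some $\rho\in[3I/4n,MI/n]$ satisfies $\rho\,|A\cap\{v\ge\rho\}|\ge cI/\log M$. Take $\Gamma=\{|v'|\ge\rho'\}$ with $\rho/2\le\rho'\le2\rho/3$. Then $\{v\ge\rho\}\subset\Gamma\subset\{v\ge\rho/6\}$, so $|\Gamma|\le6/\rho$, and the three bounds follow. ∎

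For $1\le K\le N$, put $\Theta=\exp(\log^73K)$ if $K\le L^{100}$, and $\Theta=K$ otherwise. Thus $K\le\Theta\le Ke^{C\lambda^7}$.

**Lemma 2.** *If $|A-A|\le CK^4|A|$, then $A$ is covered by $\Theta^C$ translates of a set $P$ with $\ell(P)\le CK^{1/20}L$ and $|P-P|\le\Theta^C|A|$.*

*Proof.* By Plünnecke and Ruzsa, it suffices to describe at this cost a set $W\subset rA-rA$, with $r$ absolute and $|W|\ge\Theta^{-C}|A|$. We then take $P=W-W$.

If $K\le L^{100}$, Sanders's theorem gives $W$ at cost $O(L\log^63K)$, because a subgroup of $\mathbb Z_N$ has one generator. *This is the only place where cyclicity matters.*

Otherwise we use the inclusion of Katz and Koester [16], iterated as in [17]. Put $\alpha=1/400$. For nonempty $A'\subset A$, let
$$Y=A-A',\qquad Z=\{t:|A'\cap(A'+t)|\ge|A'|^2/(2|A-A|)\}.$$
Then $|Z|\ge|A'|/2$. Start with $A'=A$. Replace $A'$ by $A'\cap(A'+t)$, with $t\in Z$, whenever this divides $|Y|$ by at least $K^\alpha$. Since $|A|\le|Y|\le K^5|A|$, we stop after boundedly many steps, with $|A'|\ge K^{-C}|A|$.

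Now $A-(A'\cap(A'+t))\subset Y\cap(Y-t)$, so $|Y\cap(Y-t)|\ge K^{-\alpha}|Y|$ for all $t\in Z$. Hence $\int|f_{1_Y}|^2|f_{p_Z}|\ge K^{-\alpha}|Y|$. Jensen's inequality and $|f_{1_Y}|\le|Y|$ give
$$I_d(Z)\ge K^{-2\alpha d}|Z|/|Y|\ge K^{-3\alpha d}$$
for a large absolute $d$. Lemma 1, applied to $Z\subset A-A$ with $M=K^{3\alpha}$, gives $W$ at cost $CK^{0.03}L^2\le CK^{1/20}L$. ∎

Now let $A$ be nonempty, with $E(A)\ge\mu|A|^2$. We look for a set $\Gamma$ such that, with $s=|A\cap\Gamma|$,
$$\ell(\Gamma)+L\le CsL/\mu,\qquad|\Gamma|\le s\,(|A|/\mu)^Ce^{C\lambda^7}.\tag{5}$$
Replace $A$ by a subset maximizing $E(A)/|A|^2$, and write $n=|A|$ and $E=E(A)=n^3/K$. Then
$$E(A')\le(|A'|/n)^2E\qquad(A'\subset A).\tag{6}$$
It is enough to obtain $\ell(\Gamma)+L\le C(sK/n)L$ and $|\Gamma|\le\Theta^Cn$.

While the remaining part $X$ of $A$ has energy at least $E/16$, remove from it a set given by Reiher–Schoen. That set has at least $\frac12\sqrt{E(X)/|X|}\ge n/(8\sqrt K)$ points. By the triangle inequality in $L^4$, the union $A_0$ of the removed sets has $E(A_0)\ge E/16$, so $|A_0|\ge n/4$. Lemma 2 gives at most $8\sqrt K$ sets $P_i$, of total cost $CK^{0.55}L$. It also partitions $A_0$ into at most $\Theta^C$ *cells*, each contained in a translate of some $P_i$. If $K$ is bounded, the translate containing the largest cell answers the question. Assume therefore that $K$ is large.

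Let $r(\xi)$ count the representations of $\xi$ as a difference in $A_0$. As in [12], we separate popular differences from the others. One of the sets $\{r\le K^{-2/3}n\}$ and $\{r>K^{-2/3}n\}$, call it $\Delta$, satisfies $\sum_\Delta r^2\ge E/32$. Give each pair $(a,b)\in A_0^2$ the symmetric weight $w(a,b)=(r1_\Delta)(b-a)$.

Delete successively the points of weighted degree below $n^2/(128K)$. The remaining set $A_1$ carries total weight at least $E/64$. By Cauchy–Schwarz this weight is at most $\sqrt{E(A_1)E}$, so (6) gives $|A_1|\ge n/64$. For $R\subset A_1$, put $w_b=\sum_{a\in R}w(a,b)$. Then
$$\sum_{b\in A_1}w_b\ge|R|n^2/(128K).\tag{7}$$

*Suppose first that $r\le K^{-2/3}n$ on $\Delta$.* Let $U,U'$ be independent samples of $k\le K^{2/3}$ points of $A$. For $b\in A_1$, there are $w_b\le K^{-2/3}n|R|$ pairs $(u,u')\in A_0^2$ with $u-u'\in\Delta\cap(b-R)$. At most $|R|$ of them have a given first coordinate, and likewise for the second. The number $Z_b$ of such pairs drawn in $U\times U'$ therefore satisfies
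$$\mathbf EZ_b=k^2w_b/n^2,\qquad\mathbf EZ_b^2\le(1+3k|R|/n)\,\mathbf EZ_b .$$
Use $\mathbf P(Z_b>0)\ge(\mathbf EZ_b)^2/\mathbf EZ_b^2$ and (7). For some $U,U'$ we get
$$|(R+U-U')\cap A_1|\ge2^{-9}K^{-1}\min(k^2|R|,kn).$$

Start with the trace $R$ of a cell on $A_1$, chosen with $|R|\ge\Theta^{-C}n$, and iterate with $k=\lceil K^{3/5}\rceil$. After $q=O(\log\Theta/\log K)=O(\log^6K)$ rounds, $|R|\ge2^{-9}K^{-2/5}n$. One more round with $k=\lfloor K^{2/3}\rfloor$ gives $|R|\ge cK^{-1/3}n$. Let $\Gamma$ be the sum of the initial translate of $P_i$ and all the sets $U-U'$. It costs $CK^{2/3}L$, and $|\Gamma|\le|P_i|K^{2q+2}\le\Theta^Cn$, as required.

*Suppose next that $r>K^{-2/3}n$ on $\Delta$.* Draw $\xi\in\Delta$ with probability proportional to $r(\xi)^2$. Then $\mathbf P(b\in R+\xi)\ge\pi_b$, where $\pi_b=K^{1/3}w_b/n^2\le K^{1/3}|R|/n$. Let $\Xi$ consist of $k=\lceil K^{5/6}\rceil$ independent draws, and let $Y=|(R+\Xi)\cap A_1|$. By (7),
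$$\mathbf EY\ge\sum_b\frac{k\pi_b}{1+k\pi_b}\ge2^{-8}\min(K^{1/6}|R|,n/K).$$
Omitting one draw lowers $Y$ by at most $|R|$, and these $k$ losses add up to at most $Y$. The Efron–Stein inequality thus gives $\operatorname{Var}Y\le|R|\,\mathbf EY$. Put $\nu=2^{-9}n/K$. If $|R|\le\nu$, then $\mathbf EY\ge|R|$, and the Paley–Zygmund inequality gives $Y\ge\mathbf EY/2$ with probability at least $1/8$.

At least half of the points $a\in A_1$ lie in a cell whose trace on $A_1$ has at least $\Theta^{-C}n$ points. This trace is contained in $a+P_i-P_i$ for some $i=i(a)$. Take $q=\lceil C\log\Theta/\log K\rceil$ independent copies of $\Xi$, adjoin $0$ to each, and put
$$W_i=P_i-P_i+\Xi_1+\dots+\Xi_q,\qquad|W_i|\le\Theta^Cn.$$
For each such $a$, Markov's inequality for the number of rounds needed gives $|(a+W_{i(a)})\cap A_1|\ge\nu$ with probability at least $1/2$. Fix the draws so that this holds on a set $A_2$ of at least $n/256$ points $a$.

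Start with $X=\emptyset$. Whenever some $a\in A_2$ has at least $\nu/2$ points of $(a+W_{i(a)})\cap A_1$ outside $X$, add $a+W_{i(a)}$ to $X$. This happens at most $2^{10}K$ times. At the end,
$$\Gamma=\bigcup_i\{t:|(t+W_i)\cap X|\ge\nu/2\}$$
contains $A_2$ and costs $CKL$. Its size is at most $\sum_i2|W_i||X|/\nu\le\Theta^Cn$. We have proved an analogue of Freiman's lemma for energy.

**T1.** *Every nonempty $A\subset\mathbb Z_N$ with $E(A)\ge\mu|A|^2$ admits a set $\Gamma$ satisfying (5).*

The factor $(|A|/\mu)^C$ is too large for our purpose. To remove it we use phases as well as supports. Put
$$\|A,B\|=\max_{|x|\le1_A}\sum_{\omega\in B}|f_x(\omega)|.$$
By duality this is symmetric in $A$ and $B$. It is subadditive in each set, and at most $\sqrt{N|A||B|}$. Call two nonempty sets *$\delta$-coupled* if $\|A,B\|\ge\delta\sqrt{N|A||B|}$. For such a pair $|A||B|/N\ge\delta^2$, and Hölder's inequality gives
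$$E(A)/|A|^2\ge\delta^4N/|B|.\tag{8}$$
Moreover, some $g:B\to\{\pm1,\pm i\}$ has $\sum_A|f_g|\ge\frac12\|A,B\|$. By Cauchy–Schwarz and Parseval,
$$A^\flat=\Big\{t\in A:|f_g(t)|\ge\tfrac\delta4\sqrt{N|B|/|A|}\Big\}\quad\text{satisfies}\quad|A^\flat|\ge\delta^2|A|/16.\tag{9}$$
Every nonempty $A'\subset A^\flat$ is $\frac\delta4\sqrt{|A'|/|A|}$-coupled to $B$.

The next lemma locates one set of a coupled pair from a rough envelope of the other.

**Lemma 3.** *Fix $C_0$ and $d$, and let $N$ be large. Let $S,V$ be $Q^{-1}$-coupled, with $\lambda\le Q\le L^{C_0}$ and $K=|S||V|/N\ge e^{\lambda^3}$. Let $V\subset V'$, and suppose that $R=|V'|/|V|$ satisfies*
$$R\le K^{C_0},\qquad R\,I_d(S)\le L^{C_0}.$$
*From $V'$, boundedly many parameters and a suitably labelled random sample of at most $Q^CK$ points of $S$, one constructs with probability at least $1/2$ a set $\Gamma$ with $|\Gamma|\le Q^C|S|$ and $|S\cap\Gamma|\ge Q^{-C}|S|$.*

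*Proof.* Put $n=|S|$ and $D=\lceil\lambda\rceil$. Choose labels $\zeta$ on $S$ so that, for $x=\zeta p_S$ and $f=f_x$, the mean of $|f|$ on $V$ is at least $1/(2Q\sqrt K)$. The mean of $|f|^2$ on $V$ is at most $1/K$. Hence $1/(8Q)\le\sqrt K|f|\le8Q$ on a proportion at least $1/(32Q^2)$ of $V$. So there is $\gamma\ge1/(8Q\sqrt K)$ such that
$$V_0=\{\omega\in V:\big||f(\omega)|-\gamma\big|\le\gamma/D\}\quad\text{satisfies}\quad|V_0|\ge Q^{-C}|V|.$$

Let $F_0,\dots,F_{2D+1}$ be independent empirical estimates of $f$, each made from $k=\lceil Q^{C'}K\rceil$ labelled points. Here $C'$ is large, so that $k\gamma^2\ge100D^2$. Put
$$W=\{\omega\in V':|F_0(\omega)|\le\gamma(1+2/D)\}.$$
Each point of $V_0$ lies in $W$ with probability at least $0.99$. A point where $|f|=\gamma(1+2/D+s)$, with $s\geq0$, lies in $W$ with probability at most $4e^{-D^2s^2}$, while $(|f|/\gamma)^{4D}\le e^{8+4Ds}$ there. So with probability at least $0.9$,
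$$|W\cap V_0|\ge|V_0|/2,\qquad\int1_W|f|^2\max(1,|f|/\gamma)^{4D}\le C/n.\tag{10}$$

Fix such a $W$, and define $u$ by
$$f_u=\gamma^{-2D}1_WF_1\overline{F_2}F_3\cdots\overline{F_{2D}}F_{2D+1}.$$
Write $F_j=f+\xi_j$ and expand. This gives $u=u_0+u_1+u_2$, where $u_0$ involves no $\xi_j$, $u_2$ involves all of them, and $u_1$ collects the other terms. By (10),
$$\|u_0\|_2^2\le C/n,\qquad\langle u_0,x\rangle=\gamma^{-2D}\int1_W|f|^{2D+2}\ge\beta/n,$$
where $\beta=Q^{-C}$ does not depend on $C'$. By independence and (10),
$$\mathbf E\|u_1\|_2^2\le\frac Cn\sum_{j=1}^{2D}\binom{2D+1}j(k\gamma^2)^{-j}\le\frac{CD}{nk\gamma^2}.$$
For $C'$ large, $\|u_1\|_2\le\beta/(2\sqrt n)$ with probability at least $0.9$. In that case $\sum_S|u_0+u_1|\ge\beta/2$, so $|u_0+u_1|\ge\beta/4n$ on at least $c\beta^2n$ points of $S$. Also $|u_0+u_1|\ge\beta/16n$ on at most $Cn/\beta^2$ points of $G$. Therefore $\Gamma=\{|u|\ge\beta/8n\}$ will do, provided that
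$$\|u_2\|_\infty\le\beta/16n.\tag{11}$$

To prove (11), define $y_j$ by $f_{y_j}=1_W\prod_{1\le i\le j}\sqrt k\,\xi_i$, with the even factors conjugated. With probability $1-o(1)$, every factor is bounded by $C\sqrt L$. Let $\mathcal M_r$ consist of the translates of convolutions of $r$ factors, each $p_S$ or $p_{-S}$. Put
$$\|y\|_{(r)}=\max_{\mu\in\mathcal M_r}\|y\|_{\ell^2(\mu)},\qquad\text{so that}\quad\|y\|_{(0)}=\|y\|_\infty.$$
For $\mu\in\mathcal M_r$ we have $\mu\le1/n$ if $r\ge1$, and $\mu\le I_d(S)/n$ if $r\ge2d$. Both $\|y_0\|_\infty$ and $\|y_0\|_2^2$ are at most $|V'|/N=RK/n$. Hence
$$\|y_0\|_{(r)}\le RK/n\quad(r\ge0),\qquad\|y_0\|_{(r)}\le L^{C_0}\sqrt K/n\quad(r\ge2d).\tag{12}$$

Given $y_{j-1}$, the vector $\sqrt k\,y_j$ is a sum of $k$ independent copies of $Z-\mathbf EZ$. Here $Z$ is a unimodular multiple of $y_{j-1}(\cdot\mp t)$, with $t$ uniform in $S$. In $\ell^2(\mu)$, for $\mu\in\mathcal M_r$, we have $\|Z\|\le\|y_{j-1}\|_{(r)}$ and $\mathbf E\|Z\|^2\le\|y_{j-1}\|_{(r+1)}^2$. If $r\ge1$ and $\psi$ is a unit vector of $\ell^2(\mu)$, Parseval's formula gives
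$$\mathbf E|\langle Z,\psi\rangle_\mu|^2\le n^{-1}\|f_{y_{j-1}}\|_\infty^2\|\psi\mu\|_2^2\le(CL)^{2D}/n^2.$$
Since $K\ge e^{\lambda^3}$, we have $(CL)^{D+1}\le\sqrt K$ and $CL/\sqrt k\le K^{-1/3}$. Apply Talagrand's inequality with $s=2L$ to the $O(D^3N)$ triples $(j,r,\mu)$ with $j,r\le2D+1$. With probability $1-o(1)$,
$$\begin{aligned}\|y_j\|_{(0)}&\le C\sqrt L\,\|y_{j-1}\|_{(1)}+K^{-1/3}\|y_{j-1}\|_{(0)},\\ \|y_j\|_{(r)}&\le2\|y_{j-1}\|_{(r+1)}+K^{-1/3}\|y_{j-1}\|_{(r)}+\sqrt K/n\qquad(r\ge1).\end{aligned}$$

Iterate from $(j,r)=(2D+1,0)$. The factor $C\sqrt L$ occurs at most once in each term. A term reaching $j=0$ either has $r\ge2d$, or carries at least $D$ factors $K^{-1/3}$, which absorb $RK$. Since $C^D=L^{O(1)}$, (12) gives $\|y_{2D+1}\|_\infty\le L^{O(1)}\sqrt K/n$. Thus
$$\|u_2\|_\infty=(k\gamma^2)^{-D}k^{-1/2}\|y_{2D+1}\|_\infty\le\lambda^{-2\lambda}L^{O(1)}/n,$$
which implies (11) for large $N$. ∎

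Now let $A,B$ be $\delta$-coupled, with $\delta\ge L^{-10}$. Put $n=|A|$ and $K=n|B|/N$. We look for $\Gamma$ such that, with $s=|A\cap\Gamma|$,
$$s\ge\frac{\delta^2n}{64},\qquad|\Gamma|\le se^{C\lambda^7},\qquad\ell(\Gamma)+L\le(2/\delta)^CK(L+\lambda^C\log n).\tag{13}$$

A subset of $A^\flat$ with at least $\delta^2n/64$ points is $\delta^2/32$-coupled to $B$. By (8), T1 applies to it with $\mu=c\delta^8n/K$. Applying T1 repeatedly, we cover half of $A^\flat$ by a set $\Gamma_0$ with
$$\ell(\Gamma_0)\le C\delta^{-8}KL,\qquad|\Gamma_0|\le n\max(1,K)^Ce^{C\lambda^7}.$$
If $K\le e^{\lambda^7}$, this proves (13). Otherwise $|\Gamma_0|\le ne^{h_*}$ for an integer $h_*=O(\log K)$. Note that $K\le n$.

Put $Q=C\lambda/\delta^2$. It now suffices to prove the following claim, and to apply it to the uncovered part of $A^\flat\cap\Gamma_0$ until fewer than $\delta^2n/64$ points remain.

*Given $\Gamma_0$, and any $A'\subset A^\flat\cap\Gamma_0$ with $|A'|\ge\delta^2n/64$, there is a set $\Gamma$ meeting $A'$ in $s'\ge1$ points, of size at most $Q^Cs'$ and of cost at most $Q^C(s'/n)K\log n$.*

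Take $M=K^{1/10}$ and an absolute $d\geq2$ with $M^{-d}\le e^{-h_*}$. We split each of the sets $X=A'$ and $X=B$ into layers. For $h=1,\dots,h_*$ in turn, while the remaining part of $X$ has $I_d\ge e^{-h}$, apply Lemma 1 to it and move the captured points into the layer $X_h$. What is left forms $X_{h_*+1}$. There are $O(M^2L)$ applications, of total cost at most $K^{2/3}$. The layers have two properties.

* If $X_{\ge h}$ is nonempty, then $I_d(X_{\ge h})\le e^{1-h}$.
* For $h\le h_*$, the set $X_{\le h}$ lies in a described set of size at most $L^Ce^h|X|$. For $X=A'$ this also holds when $h=h_*+1$, thanks to $\Gamma_0$.

Next we use the dyadic decomposition of Rademacher and Menshov. The pairs of layer indices are partitioned into $O(L)$ rectangles: the diagonal points, and the products of the two halves of a dyadic interval, in either order. These form $O(\lambda)$ generations, and within one generation the rectangles have disjoint projections. Each rectangle defines a pair $A_1\subset A'$, $B_1\subset B$. By Cauchy–Schwarz, $\sum\sqrt{|A_1||B_1|}\le C\lambda\sqrt{|A'||B|}$.

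The rectangles with $|A_1|<L^{-50}|A'|$ or $|B_1|<L^{-50}|B|$ contribute only $O(L^{-24})\sqrt{N|A'||B|}$ to $\|A',B\|$. Hence some other rectangle gives a $Q^{-1}$-coupled pair $A_1,B_1$. For this pair, $K_1=|A_1||B_1|/N$ lies between $L^{-C}K$ and $K|A_1|/n$. There are two cases. In both, the two properties of the layers and the monotonicity of $|X|^{2d-1}I_d(X)$ give $R\le L^Ce^h$ and $I_d(S)\le L^Ce^{-h}$, so that Lemma 3 applies.

*First case: $A_1\subset A'_{\ge h}$ and $B_1\subset B_{\le h}$, with $h\le h_*$.* Apply Lemma 3 to $S=A_1$ and $V=B_1$. By (4), with $S'=\Gamma_0$, each sample point costs $O(\log n)$.

*Second case: $A_1\subset A'_{\le h}$ and $B_1\subset B_{\ge h}$, with $h\le h_*+1$.* Form $B_1^\flat$ as in (9), relative to $A_1$. Apply Lemma 3 to $S=B_1^\flat$ and $V=A_1$, with $32Q^2$ in place of $Q$. Since $|S||V|\ge N$, each sample point again costs $O(\log n)$, by (4) with $S'=G$. We obtain a set $\Gamma^*$ of size at most $Q^C|B_1|$, such that $B_2=B_1^\flat\cap\Gamma^*$ has at least $Q^{-C}|B_1|$ points.

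It remains to return to $A_1$. The sets $A_1,B_2$ are $Q^{-C}$-coupled. By (9), there are labels $g$ on $B_2$ such that $\phi=f_g/|B_2|$ has modulus at least $\gamma=Q^{-C}K_1^{-1/2}$ on $Q^{-C}|A_1|$ points of $A_1$. By Parseval, $|\phi|\ge\gamma/3$ on at most $Q^C|A_1|$ points of $G$. With probability at least $1/2$, a sample of $C\gamma^{-2}\log|\Gamma_0|$ points of $B_2$ approximates $\phi$ within $\gamma/3$ on $\Gamma_0$. By (4), with $S'=\Gamma^*$, each of these points costs only $O(\log Q)$. Let $\Gamma$ be the part of $\Gamma_0$ where the approximation has modulus at least $2\gamma/3$.

In both cases $|\Gamma|\le Q^C|A_1|$, $|A_1\cap\Gamma|\ge Q^{-C}|A_1|$, and the cost is at most $Q^CK_1\log n$. The claim follows, and with it our second statement.

**T2.** *If $A,B\subset\mathbb Z_N$ are $\delta$-coupled and $\delta\ge L^{-10}$, there is a set $\Gamma$ satisfying (13).*

We return to (ii). Let $\varepsilon=\eta/25$, $\gamma_j=(1-\varepsilon)^j$ and $w_j=\gamma_j^2-\gamma_{j+1}^2$. Let $J$ be the first index with $\gamma_J^2\le\varepsilon/T$; sums over $j$ run from $0$ to $J$. We have $\varepsilon\gamma_j^2\le w_j$ and $\sum_{j\ge i}w_j\le\gamma_i^2$. Also
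$$(1-\varepsilon)^2\min(a,1)^2-\varepsilon/T\le\sum_jw_j1_{a\ge\gamma_j}\le a^2\qquad(a\ge0).\tag{14}$$

Let $\|z\|_1=1$, $\theta=\|z\|_2^2\ge1/T$ and $f=f_z$. We first cut $z$ into pieces. Let $H$ be a large constant depending on $\varepsilon$, and put $L^*=L+\lambda^C\log(4HT)$, with $C\ge7$ at least as large as in (13). Let $a_0$ be the power of two in $(\theta/2,\theta]$. For the integers $l$ with $2^l\ge1/H$, put
$$a_l=2^la_0,\qquad A_l=\{t:a_l/2<|z(t)|\le a_l\}.$$
The part $y$ of $z$ outside these sets has $\|y\|_2^2\le\theta/H$. With $l_+=\max(l,0)$,
$$|A_l|\le4HT,\qquad a_l|A_l|\le8\cdot2^{-l_+},\qquad\|z1_{A_l}\|_2^2\le\min(1,2^l)\,\theta.\tag{15}$$

For $j=0,\dots,J$ in turn, do the following as long as possible. Find $l$ and a set $\Gamma$ containing $s\ge1$ unassigned points of $A_l$, with
$$|\Gamma|\le se^{C\lambda^7},\qquad\ell(\Gamma)+L\le HL^*\,sa_l\,\gamma_j^{-2},\tag{16}$$
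where $C$ is the constant of (13). Declare these points a *piece* of rank $j$ and weight $sa_l$. The weights of all pieces add up to at most $2$. Points never assigned receive rank $J+1$.

Let $g_j$ be the transform $f_x$ of the restriction $x$ of $z$ to the points of rank at most $j$. Put $\mathcal E_j=\{|f-g_j|>\varepsilon\gamma_j\}$. We claim that, for $H$ and then $N$ large,
$$\sum_jw_j|\mathcal E_j|/N\le\varepsilon\theta/4.\tag{17}$$

Let $x_{i,l}$ be the restriction of $z$ to the $n$ points of rank $i\ge1$ in $A_l$. Let $B=\{|f_{x_{i,l}}|\ge\gamma\}$, supposed nonempty. These $n$ points are $\delta$-coupled to $B$, where $\delta^2=\gamma^2|B|/(Na_l^2n)$, and then $K=\delta^2(a_ln)^2/\gamma^2$. If $\delta\ge L^{-10}$, T2 and (15) give a set $\Gamma$ of the size allowed in (16), with
$$\ell(\Gamma)+L\le(2/\delta)^CL^*sa_l2^{-l_+}\gamma^{-2}.$$
But no choice satisfying (16) was left at the end of stage $i-1$. This bounds $\delta$, and for some $0<c\le1/2$ we get in all cases
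$$\gamma^2|B|/N\le C\|x_{i,l}\|_2^2\Big(\big(2^{l_+}H\gamma^2/\gamma_{i-1}^2\big)^{-c}+L^{-20}\Big).\tag{18}$$

On $\mathcal E_j$, either $|f_y|\ge\varepsilon\gamma_j/2$, or there are $i>j$ and $l$ with
$$|f_{x_{i,l}}|\ge\frac{\varepsilon\gamma_j}{20(i-j)^2(1+l^2)}.$$
Use (14) for the first alternative and (18) for the second. The ratio $\gamma_{i-1}/\gamma_j$ decays geometrically in $i-j$, and $J$ and $|l|$ are $O_\varepsilon(L)$. Summing over $j$, then over $i$ with (15), bounds the left side of (17) by
$$\frac{4\theta}{\varepsilon^2H}+C_\varepsilon\theta\sum_{l:A_l\ne\emptyset}\min(1,2^l)\Big(H^{-c}(1+l^2)^32^{-cl_+}+L^{-11}\Big)\le C_\varepsilon\theta\,(H^{-c}+L^{-10}).$$
This proves (17).

We now run the descent of [7] twice on a set $\Lambda$ of at most $4m$ frequencies. The first run has a small potential. The second visits few points.

Let $\sigma_\nu$ and $\Gamma_\nu$ be the weight and the set attached to the piece $\nu$. The unit disc lies in the convex hull of $\pm2,\pm2i$. So there are probabilities $p_\nu$ on $\Gamma_\nu\times\{\pm2,\pm2i\}$, each with first marginal uniform on its piece, such that
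$$g_j(\omega)=\sum_{\operatorname{rank}\nu\le j}\sigma_\nu\,\mathbf E_{(t,\zeta)\sim p_\nu}\,\zeta e(-\omega t/N).$$
A decoder computes the same expression with probabilities $q_\nu$, initially uniform. The potential $\sum\sigma_\nu\mathrm{KL}(p_\nu\|q_\nu)$, where KL is relative entropy, starts below $C\lambda^7$ by (16).

For $j=0,\dots,J$, go through $\Lambda$ in order. At $\omega$, the *error* is $g_j(\omega)$ minus the computed value. If its modulus is at most $\varepsilon\gamma_j$, write "pass", and the decoder keeps its value $\tilde g_j(\omega)$. Otherwise write a correction $v\in\{\pm1,\pm i\}$ with $\operatorname{Re}(v\cdot\text{error})\ge\varepsilon\gamma_j/2$. The decoder multiplies each $q_\nu$ of rank at most $j$ by
$$\exp\big(h\operatorname{Re}(v\zeta e(-\omega t/N))\big),\qquad h=\varepsilon\gamma_j/16,$$
normalizes, and tries $\omega$ again. By Hoeffding's lemma, the potential drops by at least $h\varepsilon\gamma_j/2-4h^2=\varepsilon^2\gamma_j^2/64$. The numbers $n_j$ of corrections therefore satisfy $\sum\gamma_j^2n_j\le C_\varepsilon\lambda^7$. Put
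$$B_j=\{\omega\in\Lambda:|\tilde g_j(\omega)|\ge(1-2\varepsilon)\gamma_j\}.$$

In the second run the target is $f$ at every level, and level $j$ visits only $B_j$. We treat $z$ as a single piece of weight $1$, with $\Gamma=G$ and first marginal $|z|$. The potential starts below $\log4N$, so the numbers $n_j'$ of corrections satisfy $\sum\gamma_j^2n_j'\le C_\varepsilon L$. Let $\Sigma_j$ be the part of $B_j$ where the value kept has modulus at least $(1-\varepsilon)\gamma_j$. With $F_j=\{|f|\ge\gamma_j\}$ and $F_j^*=\{|f|\ge(1-4\varepsilon)\gamma_j\}$, we have
$$B_j\subset F_j^*\cup\mathcal E_j,\qquad(F_j\cap\Lambda)\setminus\mathcal E_j\subset\Sigma_j\subset F_j^*.\tag{19}$$

The *record* of $B_j$ consists of $j$, the sets and weights of the pieces of each rank up to $j$, and the symbols of the first run up to level $j$. The record of $\Sigma_j$ also contains those of the second run. Given $\Lambda$, a record determines its set.

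Charge $\beta$ for "pass" and $\log(8/\beta)$ for a correction, with $\beta=\varepsilon^3/8T$ in the first run and $\beta=\varepsilon^3$ in the second. Since $e^{-\beta}+\beta/2\le1$, inequality (3) extends to the family of all possible records, which does not depend on $z$. Let $b_j$ and $b_j'$ be the costs of the records of $B_j$ and $\Sigma_j$. Put $u=\varepsilon^2m/T$, and write $[X]=\sum_jw_j|X_j|$ for a sequence of sets $X_j$. A cost incurred at level $i$ receives total weight at most $\gamma_i^2$. So (16) and (2) give
$$\sum w_jb_j\le\frac u2+C_\varepsilon L^*\le u,\qquad\sum w_jb_j'\le u+\varepsilon^2[B]+C_\varepsilon L\le2u+\varepsilon^2[B].\tag{20}$$

Finally, let $\Omega'$ be an independent copy of $\Omega$, and take $\Lambda=\Omega\cup\Omega'$. Given $1_\Omega+1_{\Omega'}$, the nonzero values of $1_\Omega-1_{\Omega'}$ are independent signs. Use their exponential moment at $\pm\varepsilon$ and sum over records. With probability at least $1-2e^{-u}$, every set $X$ having a record of cost $b$ satisfies
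$$\big||X\cap\Omega|-|X\cap\Omega'|\big|\le\tfrac\varepsilon2|X|+(b+u)/\varepsilon.\tag{21}$$

Suppose that $|\Omega|\le2m$ and that (ii) fails for some $z$, chosen from $\Omega$ alone and normalized as above. Then, with probability at least $1/2$ over $\Omega'$,
$$|\Omega'|\le2m,\qquad\Big|\sum_{\Omega'}|f|^2-m\theta\Big|\le\varepsilon m\theta,\qquad[\mathcal E\cap\Omega']\le\varepsilon m\theta.\tag{22}$$
The first two bounds follow from Chebyshev's inequality, since $|f|\le1$. The third follows from (17) and Markov's inequality.

Assume that (21) and (22) both hold, and recall that $u\le\varepsilon^2m\theta$. By (14) and (19), $[B\cap\Omega']\le2m\theta$. By (20) and (21), $[B]\le4m\theta+\frac\varepsilon2[B]+2\varepsilon m\theta$, so $[B]\le5m\theta$. The same relations, applied to the sets $\Sigma_j$, give
$$[\Sigma\cap\Omega']\ge(1-6\varepsilon)m\theta,\qquad[\Sigma\cap\Omega]\ge(1-17\varepsilon)m\theta.$$
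Since $\Sigma_j\subset F_j^*$, it follows that
$$\sum_\Omega|f|^2\ge(1-4\varepsilon)^2(1-17\varepsilon)m\theta\ge(1-\eta)m\theta,$$
contrary to the choice of $z$. Hence (ii) fails with probability at most $4e^{-u}+\mathbf P(|\Omega|>2m)\le5e^{-u}$. This is our main result.

**T3.** *There is an absolute $C$, and for each $0<\eta\le1/2$ a constant $C_\eta$, such that for all $N\ge3$ and $T\ge1$, the condition*
$$\tau N\ge C_\eta\,T\big(\log N+(\log\log N)^C\log T\big)$$
*implies (ii) with probability at least $1-5\exp(-\eta^2\tau N/625T)$. Consequently, for each $a>0$, the same condition with a constant $C_a$ implies (i) with probability at least $1-N^{-a}$.*

For instance, when $T=e^{\sqrt{\log N}}$, (1) asks for about $T\log^{3/2}N$ frequencies and T3 for about $T\log N$. When $T=\sqrt N$, the two orders are $T\log^2N$ and $T\log N(\log\log N)^C$. The gain over (1) is unbounded whenever $T\to\infty$ and $T\le N^{1-a}$, with $a>0$ fixed.

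In this range the term $T\log N$ cannot be lowered. By [18], any real matrix that recovers all $2s$-term vectors by $\ell^1$ minimization has at least $cs\log(N/4s)$ rows, and $\Omega$ supplies at most $2|\Omega|$ real measurements.

**Corollary of T3.** *For $2\le T\le\exp(\log N/(\log\log N)^C)$ and $N$ large, the number of random frequencies needed for (i) has order exactly $T\log N$. No other choice of linear measurements achieves a smaller order for $\ell^1$ recovery.*

The recovery is also stable. Assume (ii) for $16T$, with $\eta=1/2$. Let $x$ be arbitrary, and let the data $b$ satisfy $\|\hat x-b\|_{\ell^2(\Omega)}\le\rho\sqrt\tau$. Let $x+z$ minimize the $\ell^1$ norm under the same constraint. For any $S$ with $|S|=T$ we have $\|z\|_1\le2\sqrt T\|z\|_2+2\|x1_{G\setminus S}\|_1$, while (ii) gives $\|z\|_2\le\|z\|_1/(4\sqrt T)+2\sqrt2\rho$. Hence
$$\|z\|_2\le T^{-1/2}\|x1_{G\setminus S}\|_1+6\rho.$$

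Three limitations should be noted. We prove only the lower half of the restricted isometry property, which is the half that recovery needs. We do not know whether the power of $\log\log N$ can be removed when $T$ is a power of $N$. And our constants are very large, so the explicit estimates of [1] remain better for small $T$.

**References**

[1] J.-P. Kahane, *Idempotents et échantillonnage parcimonieux*, C. R. Math. 349 (2011).

[2] E. Candès, J. Romberg, T. Tao, *Robust uncertainty principles*, IEEE Trans. Inform. Theory 52 (2006).

[3] E. Candès, T. Tao, *Near-optimal signal recovery from random projections*, IEEE Trans. Inform. Theory 52 (2006).

[4] M. Rudelson, R. Vershynin, *On sparse reconstruction from Fourier and Gaussian measurements*, Comm. Pure Appl. Math. 61 (2008).

[5] J. Bourgain, *An improved estimate in the restricted isometry problem*, Lecture Notes in Math. 2116 (2014).

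[6] I. Haviv, O. Regev, *The restricted isometry property of subsampled Fourier matrices*, arXiv:1507.01768.

[7] W. Burstein, A. Iosevich, B. Krause, *Fourier ratio and restricted isometry via entropic descent*, arXiv:2609.22568.

[8] J. Błasiok, P. Lopatto, K. Luh, J. Marcinek, S. Rao, *An improved lower bound for sparse reconstruction from subsampled Walsh matrices*, Discrete Analysis 2023:3.

[9] B. Green, *Counting sets with small sumset, and the clique number of random Cayley graphs*, Combinatorica 25 (2005).

[10] D. Conlon, J. Fox, H. T. Pham, L. Yepremyan, *On the clique number of random Cayley graphs and related topics*, arXiv:2412.21194.

[11] E. Croot, O. Sisask, *A probabilistic technique for finding almost-periods of convolutions*, Geom. Funct. Anal. 20 (2010).

[12] C. Reiher, T. Schoen, *Note on the theorem of Balog, Szemerédi, and Gowers*, Combinatorica 44 (2024).

[13] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012).

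[14] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.

[15] O. Bousquet, *A Bennett concentration inequality and its application to suprema of empirical processes*, C. R. Math. 334 (2002).

[16] N. Katz, P. Koester, *On additive doubling and energy*, SIAM J. Discrete Math. 24 (2010).

[17] T. Sanders, *On a nonabelian Balog–Szemerédi-type lemma*, J. Aust. Math. Soc. 89 (2010).

[18] S. Foucart, A. Pajor, H. Rauhut, T. Ullrich, *The Gelfand widths of $\ell_p$-balls for $0<p\le1$*, J. Complexity 26 (2010).
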